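\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\LL}{LL}
\DeclareMathOperator{\gldim}{gl.dim}
\DeclareMathOperator{\Ddim}{Ddim}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\THH}{THH}
\DeclareMathOperator{\TC}{TC}
\DeclareMathOperator{\lS}{\underline{Sdim}}
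\DeclareMathOperator{\uS}{\overline{Sdim}}
\newcommand{\Kinv}{K^{\mathrm{inv}}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}

\title{\bf Serre Dimension and the Dimension of\\ Bounded Derived Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Lambda$ be a finite-dimensional algebra of finite global dimension over a perfect field. We show that the dimension of its bounded derived category is at least the lower Serre dimension of $\Lambda$ minus one and, in characteristic zero, at most the upper Serre dimension. Both bounds hold for all smooth and proper dg algebras. In characteristic zero they prove a conjecture of Elagin and Lunts, and they determine the dimension for every fractionally Calabi--Yau algebra of non-integral Calabi--Yau dimension. We also deduce a lower bound for the dimension of the singularity category of a graded local self-injective algebra.
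\end{abstract}

\section{Introduction}

The dimension $\dim\cT$ of a triangulated category $\cT$, defined by Rouquier \cite{Ro2}, is the least number of cones that suffices to build every object from a single one. It was the tool behind the first examples of algebras of large representation dimension \cite{Ro1}. For an artin algebra $\Lambda$, the dimensions of the bounded derived category $D^b(\md\Lambda)$ and of the singularity category $D^b_{sg}(\md\Lambda)$ satisfy the following estimates, in which $\LL$ is the Loewy length.

\begin{theorem}\label{known}
Let $\Lambda$ be a non-semisimple artin algebra.
\begin{enumerate}
\item[(1)] {\rm(\cite{Ro2})} $\dim D^b(\md\Lambda)\leqslant\LL(\Lambda)-1$.
\item[(2)] {\rm(\cite{KK,Ro2})} $\dim D^b(\md\Lambda)\leqslant\gldim\Lambda$.
\item[(3)] {\rm(\cite{BOJ})} $\dim D^b_{sg}(\md\Lambda)\leqslant\LL(\Lambda)-2$.
\item[(4)] {\rm(\cite{ZH})} Let $\mathcal V$ be a set of simple modules, $d$ the smaller of its projective and injective dimensions, and $n$ the associated radical layer length of $\Lambda$. Then $\dim D^b(\md\Lambda)\leqslant(d+2)(n+1)-2$.
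\end{enumerate}
\end{theorem}

The bound (4) of Zheng and Huang contains (1) and (2). None of these bounds is a derived invariant, and they leave open what the dimension actually is. Lower bounds have been obtained from explicit families of modules \cite{KK,Op,Ro1} or from noetherian cohomology \cite{BIKO}.

In this paper we bound the dimension from both sides by the growth of the Serre functor. Let $A$ be a nonzero smooth and proper dg algebra over a field $k$, and let $\per A$ be its perfect derived category. The main example is a finite-dimensional algebra of finite global dimension over a perfect field, for which $\per A=D^b(\md A)$. Put $A^*=\Hom_k(A,k)$ and let $(A^*)^q$ be its $q$-th derived tensor power over $A$. Write $\inf X$ and $\sup X$ for the lowest and highest homological degrees in which a complex $X$ has homology. The {\bf lower} and {\bf upper Serre dimensions} \cite{EL} are the real numbers
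$$\lS A=\liminf_{q\to\infty}\frac{\inf\,(A^*)^q}{q},\qquad \uS A=\limsup_{q\to\infty}\frac{\sup\,(A^*)^q}{q}.$$
They are derived invariants. Our main result is as follows.

\begin{theorem}\label{main}{\rm(Theorems \ref{lower} and \ref{upper})}
Let $A$ be a nonzero smooth and proper dg algebra over a field $k$.
\begin{enumerate}
\item[(1)] In every characteristic, $\dim\per A\geqslant\lceil\lS A\rceil-1$.
\item[(2)] If $k$ has characteristic zero, then $\dim\per A\leqslant\lfloor\uS A\rfloor$.
\end{enumerate}
In particular, if $k$ has characteristic zero and the Serre functor satisfies $S^b\cong[a]$ with $a/b\notin\mathbb Z$, then $\dim\per A=\lfloor a/b\rfloor$.
\end{theorem}

Elagin and Lunts conjectured \cite[Conjecture 1.1]{EL} that
\begin{equation}\label{conj}
\dim\per A\leqslant\uS A\leqslant\Ddim A\qquad\text{whenever }\lS A=\uS A,
\end{equation}
where $\Ddim$ is the diagonal dimension. The evidence includes Elagin's computations \cite{E} and the cases of curves \cite{Or} and toric varieties \cite{FH,HHL}. Theorem \ref{main} proves \eqref{conj} in characteristic zero, and its second inequality over every field (Corollary \ref{corEL}). We do not prove the first inequality in positive characteristic. For singularity categories, we show in Theorem \ref{sing} that the bound in Theorem \ref{known}(3) is sharp up to one for every local self-injective Koszul algebra over an uncountable field.

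Both halves of Theorem \ref{main} come from making the diagonal bimodule of one algebra a direct summand of a tensor product over another. For (1) we compare $A$ with a Laurent polynomial ring, and for (2) with a tensor product of path algebras. Such a splitting exists as soon as a certain Hochschild class is the trace of a twisted endomorphism of a perfect module. We produce this module by algebraic $K$-theory. The relation between twisted endomorphisms and Hochschild homology is due to Dundas, Lindenstrauss and McCarthy \cite{DM,LM} in the connective case. An inequality between Serre dimensions gives connectivity only asymptotically, and we bridge the gap with the resolution method of Levy and Sosnilo \cite{LS}. Splittings of the same kind underlie the orbifold equivalences of \cite{CRR}.

Section 2 collects the results we quote. Section 3 contains the proofs, and Section 4 gives examples.

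\section{Preliminaries}

\subsection{The dimension of a triangulated category}

For an object $G$ of a triangulated category $\cT$, let $\langle G\rangle_1$ consist of the summands of finite sums of shifts of $G$. Let $\langle G\rangle_{n+1}$ consist of the summands of extensions of an object of $\langle G\rangle_1$ by one of $\langle G\rangle_n$, and put $\langle G\rangle_0=0$. Then $\dim\cT$ is the least $d\geqslant0$ with $\cT=\langle G\rangle_{d+1}$ for some $G$. A morphism $f$ is a {\bf $G$-ghost} if $\Hom(G[j],f)=0$ for all $j$.

\begin{lemma}[Ghost lemma, see \cite{Ro2}]\label{ghost}
A composite of $n$ $G$-ghosts whose source lies in $\langle G\rangle_n$ is zero.
\end{lemma}

A {\bf weight structure} \cite{Bo} on $\cT$ is a pair $(\cL,\cR)$ of classes closed under summands such that $\cL[-1]\subseteq\cL$, $\cR[1]\subseteq\cR$, $\Hom(\cL,\cR[1])=0$, and every object $X$ has a {\bf weight decomposition}, that is, a triangle $L\to X\to R[1]\to L[1]$ with $L\in\cL$ and $R\in\cR$. Each class determines the other by orthogonality, so both are closed under extensions. An object is {\bf bounded} if it lies in $\cL[n]\cap\cR[-n]$ for some $n$. The bounded objects form a thick subcategory closed under weight decompositions. If all objects are bounded, then $\cL\cap\cR$ generates $\cT$.

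In a compactly generated category, every set $\mathcal G$ of compact objects {\bf generates} a weight structure, with $\mathcal G\subseteq\cL$ and
$\cR=\{Y\mid\Hom(G,Y[j])=0\text{ for }G\in\mathcal G,\ j>0\}$ \cite[Theorem 5]{P}.

\subsection{Smooth dg algebras}

Let $B$ be a dg algebra over a field $F$. Modules are right modules, all tensor products are derived, and $\otimes$ means $\otimes_F$. Put $B^e=B^{\op}\otimes B$ and $X^\vee=\RHom_B(X,B)$. For a bimodule $M$, we write $M^q$ for its $q$-th tensor power over $B$, and $\HH(B;M)=M\otimes_{B^e}B$ for Hochschild homology over $F$.

The algebra $B$ is {\bf smooth} if $B\in\per B^e$, and {\bf proper} if $\dim_FH_*(B)<\infty$. If $B$ is smooth, the bimodule $B^!=\RHom_{B^e}(B,B^e)$ satisfies
\begin{equation}\label{shriek}
B^!\otimes_{B^e}W\cong\RHom_{B^e}(B,W)
\end{equation}
naturally in $W$. We let $u_B\in\HH_0(B;B^!)$ be the class corresponding to $\mathrm{id}_B$.

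If $B$ is smooth and proper, then $B^*$ and $B^!$ are mutually inverse bimodules and $S=-\otimes_BB^*$ is the Serre functor of $\per B$ \cite{Sh}. Serre duality gives
\begin{equation}\label{dual}
\inf\,(B^!)^q=-\sup\,(B^*)^{q+1}.
\end{equation}
The space $\HH_0(B;B^*)$ is dual to $\Hom_{D(B^e)}(B,B)$, so it is nonzero if $B\ne0$. In the definition of the Serre dimensions one may replace $(B^*)^q$ by $\RHom(G,S^qG)$ for any generator $G$ of $\per B$ \cite{EL}.

We also use topological Hochschild homology, and write $\inf$ for the lowest degree of a nonzero homotopy group of a spectrum.

\begin{lemma}\label{smooth}
Let $B$ be smooth over $F$. There is an integer $c$ with the following properties.
\begin{enumerate}
\item[(1)] Every morphism from a perfect module to a module $X$ with $\inf X\geqslant0$ factors through a finite iterated extension of modules $B[j]$ with $j\geqslant-c$.
\item[(2)] $\inf(X\otimes_BY)\geqslant\inf X+\inf Y-c$ for all right modules $X$ and left modules $Y$.
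\item[(3)] $\inf\THH(B;M)\geqslant\inf M-c$ for all bimodules $M$.
\end{enumerate}
Moreover, if $\inf\THH(B;M)\geqslant n$, then $\inf\HH(B;M)\geqslant n$ and $\pi_n\THH(B;M)\to\HH_n(B;M)$ is bijective.
\end{lemma}

\begin{proof}
Choose $c$ such that the bimodule $B$ is a summand of a finite iterated extension of bimodules $B\otimes B[j]$ with $|j|\leqslant c$. Then $X$ is a summand of a finite iterated extension of the modules $X\otimes B[j]$. If $\inf X\geqslant0$, these are direct sums of modules $B[i]$ with $i\geqslant-c$, and (1) follows from compactness \cite[Proposition 3.13]{Ro2}. In the same way $X\otimes_BY$ is built from the complexes $X\otimes Y[j]$, and $\THH(B;M)$ is built from the spectra $\THH(B;M\otimes B)[j]\simeq\THH(F;M)[j]$. This gives (2) and (3). The last assertion holds because $\HH(B;M)\simeq\THH(B;M)\otimes_{\THH(F)}F$, where $\THH(F)$ is connective with $\pi_0=F$.
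\end{proof}

\begin{lemma}\label{converse}
Let $A$ be a proper dg algebra over $k$, let $G\in\per A$ and let $m\geqslant0$.
\begin{enumerate}
\item[(1)] If all composites of $m$ $G$-ghosts in $\per A$ vanish, then $\per A=\langle G\rangle_m$.
\item[(2)] If $k$ has characteristic zero and $\per A=\langle G\rangle_m$, then $\per A_{k'}=\langle G_{k'}\rangle_m$ for every field extension $k'/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega$ be the cone of the evaluation map $G^\vee\otimes_kG\to A$. For a perfect module $E$, the canonical map $\gamma_E\colon E\to E\otimes_A\Omega^m$ is a composite of $m$ $G$-ghosts between perfect modules, and its cone lies in $\langle G\rangle_m$. Hence $E\in\langle G\rangle_m$ if and only if $\gamma_E=0$. This proves (1), and the criterion holds over every extension of $k$.

Suppose that $\gamma_E\neq0$ for some $E\in\per A_{k'}$. The module $E$ comes from some $E_O\in\per(A\otimes_kO)$, where $O\subseteq k'$ is a finitely generated $k$-algebra. After inverting an element of $O$, the perfect $O$-complex $\RHom(E_O,E_O\otimes_A\Omega^m)$ has free homology and $\gamma_{E_O}$ is part of a basis. Therefore $\gamma_{E_l}\ne0$, where $l$ is the residue field of a maximal ideal of $O$. But $l/k$ is finite and separable, so $E_l$ is a summand of $(E_l|_A)\otimes_kl\in\langle G_l\rangle_m$. This is a contradiction.
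\end{proof}

\subsection{Traces and algebraic $K$-theory}

Let $X\in\per B$ and let $M$ be a bimodule. Applying $M\otimes_{B^e}-$ to the evaluation map $X^\vee\otimes X\to B$ gives
$$\mathrm{tr}_X\colon\RHom_B(X,X\otimes_BM)=X\otimes_BM\otimes_BX^\vee\longrightarrow\HH(B;M).$$
This map is natural in $M$ and compatible with extension of scalars along homomorphisms of dg algebras. A class in $\HH_0(B;M)$ is a {\bf trace} if it equals $\mathrm{tr}_X(\phi)$ for some $X\in\per B$ and some $\phi\colon X\to X\otimes_BM$.

Let $K$ be nonconnective $K$-theory and $\TT$ the circle group. Following \cite{NS}, for a cyclotomic spectrum $T$ with Frobenius maps $\varphi_p\colon T\to T^{tC_p}$ we put
\begin{equation}\label{TC}
\TC(T)=\mathrm{fib}\Bigl(\varphi-\mathrm{can}\colon T^{h\TT}\longrightarrow\prod_p(T^{tC_p})^{h\TT}\Bigr).
\end{equation}
If $T$ is bounded below, the product is the profinite completion of $T^{t\TT}$ \cite[Lemma II.4.2]{NS}. The fibre $\Kinv$ of the cyclotomic trace $K\to\TC(\THH(-))$ is a localizing invariant of small stable $\infty$-categories: it ignores idempotent completion and takes Verdier quotient sequences to fibre sequences. We need four known facts.

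\begin{enumerate}
\item[(K1)] (The Dundas--Goodwillie--McCarthy theorem \cite{DGM}, in the form given in \cite{ES}.) Let $f\colon\cC\to\cD$ be an exact functor and $\cW\subseteq\cC$ a full additive subcategory. Suppose that $\cW$ and $f(\cW)$ have no self-extensions of positive degree and generate $\cC$ and $\cD$ as thick subcategories. If $f$ is surjective on morphisms between objects of $\cW$, and its kernel on $\cW$ is a nilpotent ideal, then $\Kinv(f)$ is an equivalence.

\item[(K2)] (\cite[Theorem D]{LT}.) Let $R=B\oplus M[-1]$ be the trivial square-zero extension and $T_B(M)$ the tensor algebra. Every localizing invariant takes the square with vertices $R$, $B$, $B$, $T_B(M)$ to a pullback. In particular, if $\Kinv(B)\to\Kinv(T_B(M))$ is an equivalence, so is $\Kinv(R)\to\Kinv(B)$.

\item[(K3)] (See \cite{KMN,Ra} and \cite[Section 3 and Appendix A]{AMMN}.) Give $M[-1]\subseteq R$ weight one. Then $\THH(R)=\bigoplus_{q\geqslant0}T(q)$, where $T(0)=\THH(B)$ and
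$$T(q)\simeq\TT_+\wedge_{C_q}\THH(B;M^q)[-1]\qquad(q\geqslant1).$$
The map $\varphi_p$ sends $T(q)$ to $T(pq)^{tC_p}$. The complex $\HH(R)$ has the analogous weight decomposition, compatible with the $\TT$-equivariant map $\THH(R)\to\HH(R)$.

\item[(K4)] (See \cite{BGT}.) The composite $\mathrm{ch}\colon K\to\TC\to\THH\to\HH$ is the Dennis trace. It is compatible with external products. It sends $[Z]\in K_0$ to $\mathrm{tr}_Z(\mathrm{id})$, and a unit $x\in K_1$ of a commutative algebra to $d\log x$.
\end{enumerate}

\section{Main results}

The following lemma is the link between traces and dimension.

\begin{lemma}\label{retract}
Let $A$ and $B$ be dg algebras over $F$ with $A$ smooth. Let $N$ be a $B$-bimodule and $0\neq z\in\HH_0(B;N)$. Put $U=A^{\op}\otimes B$, and suppose that
$$u_A\otimes z\in\HH_0(U;A^!\otimes N)$$
is in the image of $\mathrm{tr}_X$ for some $X\in\per U$. Then $A$ is a direct summand of $X\otimes_BY$ in $D(A^e)$, where $Y=N\otimes_BX^\vee$ and $X^\vee=\RHom_U(X,U)$.
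\end{lemma}

\begin{proof}
For a $U$-bimodule $W$, let $\Psi(W)$ be the $A$-bimodule $N\otimes_{B^e}W$. By \eqref{shriek},
$$(A^!\otimes N)\otimes_{U^e}W\cong\RHom_{A^e}(A,\Psi(W))$$
naturally in $W$. We have $\Psi(X^\vee\otimes X)=X\otimes_BY$ and $\Psi(U)=A\otimes\HH(B;N)$. The class $u_A\otimes z$ corresponds to the morphism $A\to A\otimes\HH(B;N)$, $a\mapsto a\otimes z$, which is a split monomorphism since $z\ne0$. By hypothesis it factors through $X\otimes_BY$.
\end{proof}

\subsection{Hochschild classes that are traces}

Let $\cC$ be a small stable $\infty$-category with an autoequivalence $M$. Let $\cC[M]$ consist of the compact objects in the $\infty$-category of pairs $(Y,\alpha\colon MY\to Y)$ with $Y\in\Ind\cC$. The forgetful functor is conservative, preserves colimits, and has the left adjoint $Y\mapsto\bigoplus_{i\geqslant0}M^iY$. So $\cC[M]$ is generated by the free objects on objects of $\cC$, and for $P,Q\in\cC$ we have
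\begin{equation}\label{free}
\Hom_{\cC[M]}(P,Q)=\bigoplus_{i\geqslant0}\Hom_\cC(P,M^iQ).
\end{equation}
The free functor $\cC\to\cC[M]$ has the retraction $(Y,\alpha)\mapsto\mathrm{cone}(\alpha)$, which projects \eqref{free} onto the summand $i=0$. Let $\cN(\cC,M)$ be the cofibre of $\Kinv(\cC)\to\Kinv(\cC[M])$.

\begin{lemma}\label{base}
\begin{enumerate}
\item[]
\item[(1)] If $\cC\subseteq\cD$ is a stable subcategory closed under $M^{\pm1}$, then there is a fibre sequence $\cN(\cC,M)\to\cN(\cD,M)\to\cN(\cD/\cC,M)$.
\item[(2)] Suppose that $\cC$ is generated by an additive subcategory $\cW$, and that for some $r$ we have $\Hom(\cW,M^i\cW[j])=0$ when $i\geqslant0$, $j>0$ and when $i\geqslant r$, $j=0$. Then $\cN(\cC,M)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{free}, the functor $\cC[M]\to\cD[M]$ is fully faithful. Its right orthogonal in $\Ind(\cD[M])$ consists of the pairs $(Y,\alpha)$ with $Y\in\cC^\perp\simeq\Ind(\cD/\cC)$, and this equivalence commutes with $M$. Hence $(\cD/\cC)[M]$ is the idempotent completion of $\cD[M]/\cC[M]$.

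(2) By \eqref{free}, we can apply (K1) to the retraction $\cC[M]\to\cC$.
\end{proof}

The next definition and proposition adapt the method of \cite{LS} to a category with an autoequivalence.

\begin{definition}
Let $d\geqslant1$. The pair $(\cC,M)$ has {\bf width at most $d$} if $\Ind\cC$ has a weight structure $(\cL,\cR)$ such that:
\begin{enumerate}
\item[(i)] every object of $\cC$ is bounded;
\item[(ii)] $M\cR\subseteq\cR$, and there is $r\geqslant1$ with $M^r\cR\subseteq\cR[1]$ and $M^{-1}\cR\subseteq\cR[-r]$;
\item[(iii)] every morphism from an object of $\cC$ to an object of $\cR$ factors through an object of $\cC\cap\cR[-d]$.
\end{enumerate}
\end{definition}

By orthogonality, the inclusions in (ii) are equivalent to
\begin{equation}\label{Lform}
M^{-1}\cL\subseteq\cL,\qquad M^{-r}\cL\subseteq\cL[-1],\qquad M\cL\subseteq\cL[r].
\end{equation}

\begin{proposition}\label{width}
If $(\cC,M)$ has width at most $d$ for some $d$, then $\cN(\cC,M)=0$.
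\end{proposition}

\begin{proof}
By (ii) and \eqref{Lform}, the functors $M^{\pm1}$ preserve bounded objects. Close $\cC$ in $\Ind\cC$ under shifts, cones, summands, $M^{\pm1}$ and a fixed choice of weight decompositions. This gives a small stable category $\cD$ on which $(\cL\cap\cD,\cR\cap\cD)$ is a weight structure with all objects bounded. It is generated by $\cW=\cL\cap\cR\cap\cD$, so $\cN(\cD,M)=0$ by (ii) and Lemma \ref{base}(2). By Lemma \ref{base}(1) it remains to prove that $\cN(\cC',M)=0$ for $\cC'=\cD/\cC$.

We claim that
\begin{equation}\label{drop}
\Hom_{\cC'}(L,R[j])=0\qquad\text{for }L\in\cL\cap\cD,\ R\in\cR\cap\cD,\ j\geqslant d.
\end{equation}
Such a morphism is a fraction $L\to Y\leftarrow R[j]$, where $Y$ is the cone of a map $X\to R[j]$ with $X\in\cC$. By (iii) this map factors through some $X'\in\cC\cap\cR[j-d]$. We may therefore replace $Y$ by the cone $Y'$ of $X'\to R[j]$. Both $R[j]$ and $X'[1]$ lie in $\cR[1]$, hence so does $Y'$. Thus the map $L\to Y'$ is zero, which proves \eqref{drop}.

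If $d=1$, then \eqref{drop} and (ii) show that Lemma \ref{base}(2) applies to the image of $\cW$ in $\cC'$, and we are done.

Let $d\geqslant2$. By induction it suffices to show that $(\cC',M)$ has width at most $d-1$. Let $(\cL',\cR')$ be the weight structure on $\Ind\cC'$ generated by the image of $\cL\cap\cD$. By \eqref{drop}, the image of $\cR\cap\cD$ lies in $\cR'[1-d]$. Since the objects of $\cD$ are bounded, (i) follows. Condition (ii) for $\cR'$ follows from \eqref{Lform} and the definition of $\cR'$.

For (iii), let $X\to Y$ be a morphism with $X\in\cC'$ and $Y\in\cR'$. Choose a triangle $L[-1]\to X\to R\to L$ with $L\in\cL\cap\cD$ and $R\in\cR\cap\cD$. As $\Hom(L[-1],Y)=0$, the morphism factors through $R$, which lies in $\cC'\cap\cR'[1-d]$.
\end{proof}

Call a bimodule $M$ {\bf positive} if it is invertible and $\inf M^q\to\infty$ as $q\to\infty$.

\begin{corollary}\label{nil}
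Let $B$ be a smooth dg algebra over $F$ with bounded homology, and let $M$ be a positive bimodule. Then $\Kinv(B\oplus M[-1])\to\Kinv(B)$ is an equivalence.
\end{corollary}

\begin{proof}
Let $M$ act on $\cC=\per B$ by $-\otimes_BM$, so that $\cC[M]=\per T_B(M)$. By (K2) and Proposition \ref{width}, it suffices to show that $(\cC,M)$ has finite width. The perfect modules $M^{-i}$, $i\geqslant0$, generate a weight structure on $D(B)$ with
$$\cR=\{X\mid\inf(X\otimes_BM^i)\geqslant0\text{ for all }i\geqslant0\}.$$
The numbers $\inf M^i$, $i\geqslant0$, are bounded below. So Lemma \ref{smooth}(2) gives an integer $b$ such that
\begin{equation}\label{sandwich}
\{X\mid\inf X\geqslant b\}\subseteq\cR\subseteq\{X\mid\inf X\geqslant0\}.
\end{equation}
Since $B\in\cL$ and $\inf B>-\infty$, the module $B$ is bounded, and (i) follows. Clearly $M\cR\subseteq\cR$. The other inclusions in (ii) follow for large $r$ from \eqref{sandwich} and Lemma \ref{smooth}(2), because $\inf M^r\to\infty$ and $\inf M^{-1}>-\infty$. Finally, (iii) follows from \eqref{sandwich} and Lemma \ref{smooth}(1).
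\end{proof}

For $s\geqslant0$, put $P_s=F[x_1^{\pm1},\dots,x_s^{\pm1}]$ and $\eta_s=d\log x_1\cdots d\log x_s\in\HH_s(P_s)$.

\begin{theorem}\label{realize}
Let $B$ be a smooth dg algebra over $F$ with bounded homology, let $M$ be a positive bimodule, and let $s\geqslant0$. Assume that
\begin{enumerate}
\item[(a)] $F=\Q$, or
\item[(b)] $\inf\THH(B;M^q)\geqslant-s$ for all $q\geqslant1$.
\end{enumerate}
Then, for every $z\in\HH_{-s}(B;M)$, the class $\eta_s\otimes z\in\HH_0(P_s\otimes B;P_s\otimes M)$ is a trace.
\end{theorem}

\begin{proof}
Let $R=B\oplus M[-1]$. With the notation of (K3), the spectra $T_{\geqslant q}=\bigoplus_{i\geqslant q}T(i)$ are cyclotomic, and the Frobenius maps of $T(q)=T_{\geqslant q}/T_{\geqslant q+1}$ vanish for $q\geqslant1$. Let $\widetilde K(R)$ be the fibre of $K(R)\to K(B)$. By Corollary \ref{nil}, the cyclotomic trace is an equivalence
\begin{equation}\label{KTC}
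\widetilde K(R)\simeq\TC(T_{\geqslant1}).
\end{equation}

{\it Step 1: lifting $z$ to $K$-theory.} For $q\geqslant1$ we have $T(q)^{t\TT}\simeq\THH(B;M^q)^{tC_q}$. This is profinitely complete, because $\THH(B;M^q)$ is bounded below. Hence \eqref{TC} gives
\begin{equation}\label{graded}
\TC(T(q))\simeq T(q)_{h\TT}[1]\simeq\THH(B;M^q)_{hC_q}.
\end{equation}
In particular $\TC(T(1))=T(1)^{h\TT}\simeq\THH(B;M)$. We claim that both maps
\begin{equation}\label{onto}
\pi_{-s}\TC(T_{\geqslant1})\longrightarrow\pi_{-s}\THH(B;M)\longrightarrow\HH_{-s}(B;M)
\end{equation}
are surjective.

In case (a), the second map is bijective. All Tate constructions for the groups $C_p$ vanish, so $\TC(T_{\geqslant1})=T_{\geqslant1}^{h\TT}$ and the first map splits.

In case (b), the second map is bijective by Lemma \ref{smooth}. By part (3) of that lemma, $\inf T_{\geqslant q}\to\infty$. So the inverse limits over $q$ of the spectra $T_{\geqslant q}$ and $(T_{\geqslant q})_{hC_p}$ vanish, and therefore those of $T_{\geqslant q}^{tC_p}$ and $\TC(T_{\geqslant q})$ vanish too. Thus $\TC(T_{\geqslant2})$ is the limit of a tower whose layers are the spectra \eqref{graded} with $q\geqslant2$. These layers have $\inf\geqslant-s$, and their connectivity tends to infinity. Hence $\pi_{-s-1}\TC(T_{\geqslant2})=0$, and the first map is surjective.

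By \eqref{KTC} and \eqref{onto} we can choose $y\in\pi_{-s}\widetilde K(R)$ mapping to $z$.

{\it Step 2: recovering $z$ from $\mathrm{ch}(y)$.} The projection $D\colon R\to M[-1]$ is a derivation. It defines a morphism $\delta\colon R\to M$ in $D(R^e)$, and hence a map
$$\partial\colon\HH(R)\xrightarrow{\ \delta\ }\HH(R;M)\longrightarrow\HH(B;M).$$
On the standard complex, $\partial(r_0\otimes\dots\otimes r_n)=\pm\bar r_0D(r_1)\otimes\bar r_2\otimes\dots\otimes\bar r_n$, where bars denote images in $B$. So $\partial$ vanishes outside weight one.

The weight one part $\HH(R)(1)$ is induced from the subcomplex $\HH(B;M[-1])$. Consequently the map $\HH(B;M)\simeq\HH(R)(1)^{h\TT}\to\HH(R)(1)$ is Connes' operator on this subcomplex. That operator sends $m\otimes b_1\otimes\dots\otimes b_n$ to the signed sum of its cyclic rotations, each preceded by $1$. Only the term $1\otimes m\otimes b_1\otimes\dots\otimes b_n$ survives under $\partial$. Hence $\partial\,\mathrm{ch}(y)=\pm z$, and we may assume that the sign is $+$.

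{\it Step 3: passing to $K_0$.} The product $\{x_1,\dots,x_s\}\cdot y\in K_0(P_s\otimes R)$ is the class of a perfect module $Z$. By (K4), $\mathrm{tr}_Z(\mathrm{id})=\eta_s\otimes\mathrm{ch}(y)$. Put $X=Z\otimes_RB\in\per(P_s\otimes B)$. Let $\phi\colon X\to X\otimes_BM$ be adjoint to $Z\otimes_R\delta\colon Z\to Z\otimes_RM$. By naturality of the trace,
$$\mathrm{tr}_X(\phi)=(\mathrm{id}\otimes\partial)\bigl(\mathrm{tr}_Z(\mathrm{id})\bigr)=\eta_s\otimes z,$$
as required.
\end{proof}

\subsection{A lower bound for $\dim\per A$}

\begin{theorem}\label{lower}
Let $A$ be a nonzero smooth and proper dg algebra over any field $k$, and let $s$ be an integer with $0\leqslant s<\lS A$. Then $\dim\per A\geqslant s$.

If $k$ is uncountable, then moreover $\per A\not\subseteq\langle G\rangle_s$ for every $G\in D(A)$ whose homology has countable dimension.
\end{theorem}

\begin{proof}
We take $F=k$. The bimodule $M_0=A^*[-s]$ is positive, and $\HH_{-s}(A;M_0)=\HH_0(A;A^*)\neq0$. By Lemma \ref{smooth}, the minimum
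$$-n=\min_{q\geqslant1}\ \inf\THH(A;M_0^q)$$
exists, and $n\geqslant s$. Choose $q$ attaining it and put $M=M_0^q$. Then $M$ is positive, it satisfies condition (b) of Theorem \ref{realize} with $n$ in place of $s$, and $\HH_{-n}(A;M)$ contains a nonzero class $z$.

Put $P=P_n$ and $N=M[n]$. The Koszul resolution gives $P^!\cong P[-n]$. Both $u_P$ and $\eta_n$ generate the free $P$-module $\HH_0(P;P^!)\cong\HH_n(P)$, so we can choose the isomorphism such that $u_P=\eta_n$. By Theorem \ref{realize}, the class $u_P\otimes z\in\HH_0(P\otimes A;P^!\otimes N)$ is a trace. By Lemma \ref{retract}, there is $X\in\per(P\otimes A)$ such that the bimodule $P$ is a summand of $X\otimes_AY$, where $Y=N\otimes_AX^\vee$.

We finish with the general point argument of \cite{Op,Ro2}. Suppose that $\per A\subseteq\langle G\rangle_s$. For a maximal ideal $\mathfrak m$ of $P$, the module $P/\mathfrak m\otimes_PX$ is perfect over $A$. Applying $-\otimes_AY$ gives
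$$P/\mathfrak m\in\langle G'\rangle_s\subseteq D(P),\qquad\text{where } G'=G\otimes_AY.$$
Since $X^\vee$ is perfect, $G'$ lies in the thick subcategory generated by $(G\otimes_AN)\otimes P$.

If $G$ is perfect, then $H_*(G')$ is finitely generated, so its localization at a suitable $\mathfrak m$ is free. If $H_*(G)$ has countable dimension, then $H_*(G')$ has a countable ascending filtration with finitely generated factors. For uncountable $k$ there is an $\mathfrak m$ at which all these factors are free, and again $H_*(G')_{\mathfrak m}$ is free.

In both cases $G'_{\mathfrak m}$ is a direct sum of shifts of $P_{\mathfrak m}$. So every morphism $P/\mathfrak m\to P/\mathfrak m[1]$ in $D(P_{\mathfrak m})$ is a $G'_{\mathfrak m}$-ghost. But $\Ext^*_{P_{\mathfrak m}}(P/\mathfrak m,P/\mathfrak m)$ is an exterior algebra on $n\geqslant s$ generators of degree one. Thus some composite of $s$ such ghosts is nonzero, contrary to Lemma \ref{ghost}.
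\end{proof}

\subsection{An upper bound for $\dim\per A$}

\begin{theorem}\label{upper}
Let $A$ be a nonzero smooth and proper dg algebra over a field $k$ of characteristic zero. Then $\dim\per A\leqslant\uS A$.
\end{theorem}

\begin{proof}
By \cite{To}, $A$ is obtained by extension of scalars from a smooth and proper dg algebra over a finitely generated subfield. Serre dimensions do not change under field extensions. By Lemma \ref{converse}(2) we may therefore assume that $k$ is finitely generated over $\Q$, say of transcendence degree $t$. We prove:
\begin{equation}\label{goal}
\text{if $m\geqslant0$, $m+t\geqslant1$ and $m>\uS A$, then $\per A=\langle G\rangle_m$ for some $G$.}
\end{equation}
This suffices. Indeed, if $\uS A<0$, then \eqref{goal} for $A\otimes_kk(x)$ and $m=0$ gives $A=0$. So $\uS A\geqslant0$, and we can take $m=\lfloor\uS A\rfloor+1$.

In the rest of the proof $F=\Q$, so that $\otimes$ means $\otimes_\Q$. The symbols $A^*$ and $A^!$ keep their meaning over $k$.

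{\it Step 1: $A$ as a $\Q$-algebra.} The ring $k^e=k\otimes k$ is regular and noetherian, and $k$ is its residue field at a maximal ideal of height $t$. Hence $k\in\per k^e$ and $\RHom_{k^e}(k,k^e)\cong k[-t]$. Moreover $\Ext^*_{k^e}(k,k)$ is an exterior algebra on classes $\xi_1,\dots,\xi_t$ of degree one.

It follows that $A^{\op}\otimes_kA=A^e\otimes_{k^e}k$ is perfect over $A^e=A^{\op}\otimes A$. So $A$ is smooth over $\Q$, and by adjunction
$$A^!_\Q:=\RHom_{A^e}(A,A^e)\cong\RHom_{A^{\op}\otimes_kA}\bigl(A,\RHom_{k^e}(k,A^e)\bigr)\cong A^![-t].$$

{\it Step 2: the comparison algebra.} Put $g=m+t$. Let $H$ be the path algebra over $\Q$ of a quiver of type $\mathbb A_r$. Let $C$ be the tensor product of $g-1$ copies of the Kronecker algebra over $\Q$, and put $B=H\otimes C$.

The Serre functor of $H$ satisfies $S^{r+1}\cong[r-1]$. For the Kronecker algebra, $S^q$ sends the regular module to a preinjective module in homological degree $q-1$. Therefore $\lS B=g-2/(r+1)$. Choose $r$ with $m-2/(r+1)>\uS A$.

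Let $E_H$ be the direct sum of the indecomposable $H$-modules, and put $L=E_H\otimes C$. The algebra $C$ has a projective bimodule resolution of length $g-1$. Hence every $Z\in\per(k\otimes B)$ lies in $\langle Z|_{k\otimes H}\otimes C\rangle_g$. Since $Z|_{k\otimes H}\in\langle k\otimes E_H\rangle_1$, we get
\begin{equation}\label{Bgen}
\per(k\otimes B)=\langle k\otimes L\rangle_g.
\end{equation}

{\it Step 3: a faithful functor.} The algebra $U=A^{\op}\otimes B$ is smooth over $\Q$ and has bounded homology. The $U$-bimodule $M=A^!_\Q\otimes B^*$ is invertible. By \eqref{dual},
$$\inf M^q=\inf\,(B^*)^q-qt-\sup\,(A^*)^{q+1},$$
which tends to infinity by the choice of $r$. So $M$ is positive, and Theorem \ref{realize}(a) with $s=0$ shows that every class in $\HH_0(U;M)$ is a trace.

Since $\HH_0(B;B^*)\ne0$, Lemma \ref{retract} gives $X\in\per U$ and $Y$ such that $A$ is a summand of $X\otimes_BY$ in $D(A^e)$. Consequently the functor
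$$\Phi=-\otimes_AX\colon D(k\otimes A)\longrightarrow D(k\otimes B)$$
is faithful.

As $B$ is finite-dimensional, $X\otimes_BL^\vee$ is a perfect left $A$-module. Write it as $G^\vee$ with $G\in\per A$. For $V\in D(k^e)$ and $E\in D(A)$ we have $V\otimes_kE\in D(k\otimes A)$, and there is a natural isomorphism
\begin{equation}\label{test}
H_*\RHom_{k\otimes B}\bigl(k\otimes L,\Phi(V\otimes_kE)\bigr)\cong H_*(V)\otimes_kH_*\RHom_A(G,E).
\end{equation}

{\it Step 4: counting ghosts.} Let $f\colon E\to E'$ be a composite of $m$ $G$-ghosts $f_j$ in $\per A$. Let $\xi\colon k\to k[t]$ be the nonzero product of the $\xi_i$ in $D(k^e)$. The morphisms $\Phi(\xi_i\otimes_k\mathrm{id})$ and $\Phi(\mathrm{id}\otimes_kf_j)$ lie in $\per(k\otimes B)$, and they are $(k\otimes L)$-ghosts by \eqref{test}. Thus $\Phi(\xi\otimes_kf)$ is a composite of $t+m=g$ ghosts. It vanishes by \eqref{Bgen} and Lemma \ref{ghost}. Since $\Phi$ is faithful, $\xi\otimes_kf=0$.

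Apply the functor $-\otimes_AE^\vee\colon D(k\otimes A)\to D(k^e)$. We obtain $\xi\otimes_kf_*=0$, where
$$f_*\colon\RHom_A(E,E)\longrightarrow\RHom_A(E,E').$$
If $f\ne0$, then $f_*$ is nonzero on $H_0$, so $\mathrm{id}_k$ factors through $f_*$ in $D(k)$. This forces $\xi=0$, a contradiction. Hence $f=0$, and \eqref{goal} follows from Lemma \ref{converse}(1).
\end{proof}

\begin{corollary}\label{corEL}
Every nonzero smooth and proper dg algebra $A$ over any field satisfies $\lS A\leqslant\Ddim A$. In characteristic zero, conjecture \eqref{conj} holds.
\end{corollary}

\begin{proof}
By \cite[Section 4]{EL}, the diagonal dimension bounds $\dim\per A$ from above and is subadditive under tensor products. The K\"unneth formula gives $\lS(A^{\otimes_kn})=n\lS A$. So Theorem \ref{lower} yields
$$n\lS A-1\leqslant\dim\per(A^{\otimes_kn})\leqslant n\Ddim A.$$
Now let $n\to\infty$. The remaining inequality of \eqref{conj} is Theorem \ref{upper}.
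\end{proof}

\subsection{A lower bound for $\dim D^b_{sg}(\md\Lambda)$}

Let $\Lambda=\bigoplus_{i=0}^\ell\Lambda_i$ be a finite-dimensional graded self-injective algebra with $\Lambda_0=k$, $\Lambda_\ell\ne0$ and $\ell\geqslant1$. Then $D^b_{sg}(\md\Lambda)$ is the stable category of finitely generated ungraded modules. Let $t_n$ be the highest internal degree occurring in $\Tor^\Lambda_n(k,k)$, and put $\rho=\limsup_nt_n/n$. We have $1\leqslant\rho\leqslant\ell$.

\begin{theorem}\label{sing}
If $k$ is uncountable, of any characteristic, then
$$\dim D^b_{sg}(\md\Lambda)\geqslant\lceil\ell/\rho\rceil-2.$$
In particular, if $\Lambda$ is Koszul, then $\LL(\Lambda)-3\leqslant\dim D^b_{sg}(\md\Lambda)\leqslant\LL(\Lambda)-2$.
\end{theorem}

\begin{proof}
By \cite{Y}, the stable category of finitely generated graded modules has a tilting object whose endomorphism algebra is the triangular matrix algebra $\Gamma=(\Lambda_{j-i})_{1\leqslant i,j\leqslant\ell}$. This algebra is smooth and proper. By \cite{Ke}, the stable category of all graded modules is equivalent to $D(\Gamma)$, with the finitely generated modules corresponding to $\per\Gamma$.

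Let $k(j)$ be the simple module in degree $-j$. The object $G=\bigoplus_{j=0}^{\ell-1}k(j)$ generates $\per\Gamma$, and Auslander--Reiten duality gives $Sk(j)\cong k(j+\ell)[-1]$. Suppose that $q\geqslant2$ and $\Hom(G[i],S^qG)\ne0$. By Serre duality, $\Hom(G,S^{1-q}G[i])\ne0$. So for $n=i+q-1$ there is $j>(q-2)\ell$ with $\Hom(\Omega^nk,k(-j))\neq0$, where $\Omega$ now denotes the syzygy functor.

For $n\leqslant0$ the module $\Omega^nk$ lives in degrees $\leqslant0$. Hence $n\geqslant1$ and $t_n>(q-2)\ell$. Letting $q\to\infty$ gives $\lS\Gamma\geqslant\ell/\rho-1$.

For an ungraded module $Z$, let $V(Z)$ be the graded module $Z\otimes_kk[x^{\pm1}]$, with action $(z\otimes x^i)\lambda=z\lambda\otimes x^{i+\deg\lambda}$. The functor $V$ is exact, and $V(Z)\cong\bigoplus_jZ(j)$ when $Z$ is graded. So $V$ induces a triangle functor $D^b_{sg}(\md\Lambda)\to D(\Gamma)$, and every object of $\per\Gamma$ is a summand of an object in its image.

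If $D^b_{sg}(\md\Lambda)=\langle Z\rangle_s$, then $\per\Gamma\subseteq\langle V(Z)\rangle_s$, and the homology of $V(Z)\in D(\Gamma)$ has countable dimension. Theorem \ref{lower} gives $s\geqslant\lS\Gamma\geqslant\ell/\rho-1$, which is the first assertion. If $\Lambda$ is Koszul, then $\rho=1$ and $\ell=\LL(\Lambda)-1$, and the upper bound is Theorem \ref{known}(3).
\end{proof}

\begin{remark}
(1) For a finite-dimensional algebra $\Lambda$, tensoring with $\Lambda^*$ raises $\sup$ by at most $\gldim\Lambda$. Hence $\uS\Lambda\leqslant\gldim\Lambda$, and in characteristic zero Theorem \ref{upper} refines Theorem \ref{known}(2).

(2) Both Serre dimensions of a smooth projective variety equal its dimension. As observed in \cite{EL}, the first inequality of \eqref{conj} therefore specializes to the upper bound in Orlov's conjecture \cite{Or}.

(3) The proof of Theorem \ref{upper} needs one prescribed class to be a trace. In positive characteristic the argument for the surjectivity of the two maps in \eqref{onto} breaks down outside the lowest degree, and we do not know whether the theorem remains true. Theorem \ref{lower} avoids this problem because any nonzero class of lowest degree will do.

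(4) If both Serre dimensions equal a positive integer $n$, then in characteristic zero Theorem \ref{main} leaves the two values $n-1$ and $n$. We do not decide between them.
\end{remark}

\section{Examples}

In this section $k$ has characteristic zero.

\begin{example}
Let $\Lambda=kQ_1\otimes_k\dots\otimes_kkQ_n$, where $Q_i$ is a Dynkin quiver with Coxeter number $h_i$. The Serre functor of $kQ_i$ satisfies $S^{h_i}\cong[h_i-2]$. So both Serre dimensions of $\Lambda$ equal
$$\sigma=\sum_{i=1}^n\Bigl(1-\frac2{h_i}\Bigr),$$
and $\dim D^b(\md\Lambda)=\lfloor\sigma\rfloor$ whenever $\sigma\notin\mathbb Z$. Estimates for algebras of this kind were given in \cite{E}.

If every $Q_i$ has type $\mathbb A_2$, then $\Lambda$ is the incidence algebra of the lattice of subsets of an $n$-element set. Parts (1) and (2) of Theorem \ref{known} both give the bound $n$. Theorem \ref{main} gives
$$\dim D^b(\md\Lambda)=\lfloor n/3\rfloor\qquad\text{if }3\nmid n.$$
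\end{example}

\begin{example}
Let $\Lambda$ be the incidence algebra of the Tamari lattice of binary trees with $n\geqslant2$ inner vertices. Rognerud \cite{Rog} proved that $S^{2n+2}\cong[n(n-1)]$. The number
$$\frac{n(n-1)}{2n+2}=\frac{n-2}{2}+\frac1{n+1}$$
is never an integer. Hence, for all $n\geqslant2$,
$$\dim D^b(\md\Lambda)=\lfloor n/2\rfloor-1.$$
By comparison, the bound of Theorem \ref{known}(1) is $n(n-1)/2$.
\end{example}

\begin{thebibliography}{99}
\small

\bibitem{AMMN} B. Antieau, A. Mathew, M. Morrow and T. Nikolaus, On the Beilinson fiber square, Duke Math. J. 171 (2022).

\bibitem{BIKO} P. A. Bergh, S. B. Iyengar, H. Krause and S. Oppermann, Dimensions of triangulated categories via Koszul objects, Math. Z. 265 (2010).

\bibitem{BOJ} P. A. Bergh, S. Oppermann and D. A. Jorgensen, The Gorenstein defect category, Q. J. Math. 66 (2015).

\bibitem{BGT} A. J. Blumberg, D. Gepner and G. Tabuada, Uniqueness of the multiplicative cyclotomic trace, Adv. Math. 260 (2014).

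\bibitem{Bo} M. V. Bondarko, Weight structures vs. $t$-structures; weight filtrations, spectral sequences, and complexes (for motives and in general), J. K-Theory 6 (2010).

\bibitem{CRR} N. Carqueville, A. Ros Camacho and I. Runkel, Orbifold equivalent potentials, J. Pure Appl. Algebra 220 (2016).

\bibitem{DGM} B. I. Dundas, T. G. Goodwillie and R. McCarthy, The Local Structure of Algebraic K-Theory, Springer, 2013.

\bibitem{DM} B. I. Dundas and R. McCarthy, Stable $K$-theory and topological Hochschild homology, Ann. of Math. 140 (1994).

\bibitem{E} A. Elagin, Calculating dimension of triangulated categories: path algebras, their tensor powers and orbifold projective lines, arXiv:2004.04694.

\bibitem{EL} A. Elagin and V. A. Lunts, Three notions of dimension for triangulated categories, J. Algebra 569 (2021); arXiv:1901.09461.

\bibitem{ES} E. Elmanto and V. Sosnilo, On nilpotent extensions of $\infty$-categories and the cyclotomic trace, Int. Math. Res. Not. (2022); arXiv:2010.09155.

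\bibitem{FH} D. Favero and J. Huang, Rouquier dimension is Krull dimension for normal toric varieties, Eur. J. Math. 9 (2023).

\bibitem{HHL} A. Hanlon, J. Hicks and O. Lazarev, Resolutions of toric subvarieties by line bundles and applications, Forum Math. Pi 12 (2024).

\bibitem{Ke} B. Keller, Deriving DG categories, Ann. Sci. \'Ecole Norm. Sup. 27 (1994).

\bibitem{KMN} A. Krause, J. McCandless and T. Nikolaus, Polygonic spectra and TR with coefficients, arXiv:2302.07686.

\bibitem{KK} H. Krause and D. Kussin, Rouquier's theorem on representation dimension, Contemp. Math. 406 (2006).

\bibitem{LT} M. Land and G. Tamme, On the $K$-theory of pushouts, arXiv:2304.12812.

\bibitem{LS} I. Levy and V. Sosnilo, $c$-structures and trace methods beyond connective rings, arXiv:2509.14774.

\bibitem{LM} A. Lindenstrauss and R. McCarthy, On the Taylor tower of relative $K$-theory, Geom. Topol. 16 (2012).

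\bibitem{NS} T. Nikolaus and P. Scholze, On topological cyclic homology, Acta Math. 221 (2018).

\bibitem{Op} S. Oppermann, Lower bounds for Auslander's representation dimension, Duke Math. J. 148 (2009).

\bibitem{Or} D. Orlov, Remarks on generators and dimensions of triangulated categories, Mosc. Math. J. 9 (2009).

\bibitem{P} D. Pauksztello, A note on compactly generated co-$t$-structures, Comm. Algebra 40 (2012).

\bibitem{Ra} S. Raskin, On the Dundas--Goodwillie--McCarthy theorem, arXiv:1807.06709.

\bibitem{Rog} B. Rognerud, The bounded derived categories of the Tamari lattices are fractionally Calabi--Yau, Adv. Math. 389 (2021).

\bibitem{Ro1} R. Rouquier, Representation dimension of exterior algebras, Invent. Math. 165 (2006).

\bibitem{Ro2} R. Rouquier, Dimensions of triangulated categories, J. K-Theory 1 (2008).

\bibitem{Sh} D. Shklyarov, On Serre duality for compact homologically smooth DG algebras, arXiv:math/0702590.

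\bibitem{To} B. To\"en, Anneaux de d\'efinition des dg-alg\`ebres propres et lisses, Bull. Lond. Math. Soc. 40 (2008).

\bibitem{Y} K. Yamaura, Realizing stable categories as derived categories, Adv. Math. 248 (2013).

\bibitem{ZH} J. Zheng and Z. Huang, An upper bound for the dimension of bounded derived categories, J. Algebra 556 (2020).

\end{thebibliography}

\end{document}
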